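\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Fractional Isomorphism and Canonical Labelling of Graphon Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that graph isomorphism is solvable in expected polynomial time on every random graph with independent edges whose edge probabilities are bounded away from $1$. No other assumption is made. The result covers samples from every graphon bounded away from $1$, at every level of sparsity, and it covers an arbitrary graph after random edge deletions. The main step is a structure theorem that describes the symmetry which fractional isomorphism can leave unresolved in such a graph.
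\end{abstract}
\maketitle

\section{Introduction}

Babai, Erd\H{o}s and Selkow \cite{BES} showed that the degrees of vertices and of their neighbours suffice to label almost every graph canonically. Thus fractional isomorphism, the linear relaxation of isomorphism, is almost always exact. This is a theorem about one distribution, the one sampled from the constant graphon $1/2$. Greb\'ik and Rocha \cite{GR} developed fractional isomorphism for general graphons, and there it is far from exact: any two regular graphons of equal density are fractionally isomorphic.

In this paper we study what fractional isomorphism sees in a finite \emph{sample} from a general graphon. The graphon may depend on the size of the sample, so it may encode a hardest instance of graph isomorphism. We show that the sample is nevertheless easy, provided only that no edge is almost certain to appear.

\subsection{Finite Graphs}

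Graphs $G$ and $H$ are \emph{fractionally isomorphic} if $A_GS=SA_H$ for a doubly stochastic matrix $S$. A partition of $V(G)$ is \emph{equitable} if vertices in a common part have equally many neighbours in each part. Colour refinement computes the coarsest equitable partition, with a canonical order on its parts, in polynomial time. The parameters of this partition are a complete invariant for fractional isomorphism \cite{Tin,RSU}. We call its parts \emph{classes}, and we call two distinct vertices in one class \emph{tied}.

A \emph{canonical labelling algorithm} numbers the vertices of its input so that isomorphic inputs become equal. The worst case is quasipolynomial, by Babai \cite{Bab16,Bab19}. Recent preprints lower the time for isomorphism testing to $n^{O(\log n)}$ \cite{HJ} and then to $n^{o(\log n)}$ \cite{CL,Det}.

Much more is known for random inputs. Babai and Ku\v{c}era \cite{BK} obtained linear expected time for $G(n,1/2)$. Other densities were treated in \cite{Bol,CP,LM}, and polynomial time with high probability for all $G(n,p)$ was completed by Anastos, Kwan and Moore \cite{AKM} and by Verbitsky and Zhukovskii \cite{VZ}.

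The closest results to ours concern smoothed analysis. Following Gaudio, R\'acz and Sridhar \cite{GRS}, it was shown in \cite{AKM} that any graph becomes easy, with high probability, when each pair of vertices is flipped with probability $100/n$. That perturbation adds edges between arbitrary vertices. Our results need no added edges, so they apply equally to bounded-degree, geometric and algebraic models. We need a larger rate of deletion, and neither result contains the other.

\subsection{Graphons}

A \emph{graphon} is a symmetric measurable function $W:X\times X\to[0,1]$ on a probability space $X$. The sample $G(n,W)$ is obtained by drawing $x_1,\dots,x_n\in X$ independently and joining $i$ to $j$ with probability $W(x_i,x_j)$. Conditioning on the points leads to the following model.

\begin{definition}
A random graph on $[n]$ is \emph{$\varepsilon$-soft} if each pair $e$ is an edge independently with some probability $p_e\in[0,1-\varepsilon]$.
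\end{definition}

\subsection{Fractional Isomorphism of Samples}

Logarithms are binary. Our main result is the following.

\begin{theorem}[Canonical labelling]\label{th:main}
There are an absolute constant $C$ and a deterministic algorithm that computes a canonical labelling and generators of the automorphism group of every graph, with the following property. For all $n$ and $0<\varepsilon\le 1/2$, its expected running time on every $\varepsilon$-soft random graph on $n$ vertices is at most
\[
Cn^C+2^{C(\log(1/\varepsilon))^C}.
\]
\end{theorem}

\begin{corollary}
Let $\varepsilon\ge 2^{-(\log n)^{1/C}}$. The expected running time is bounded by one fixed polynomial in $n$ on
\begin{enumerate}
\item $G(n,W)$, for every graphon $W\le 1-\varepsilon$, which may depend on $n$;
\item every $n$-vertex graph, after each edge is deleted independently with any probability $\delta\ge\varepsilon$.
\end{enumerate}
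\end{corollary}

Graphons $W\ge\varepsilon$ are handled by taking complements. To state the underlying structure theorem, fix an integer $L$ and put
\[
\lambda=2^L,\qquad s=\lambda^{1000},\qquad b=2^{L^6},\qquad B=2^{L^8}.
\]
A vertex is a \emph{hub} if its degree exceeds $s$. It is \emph{frequent} if its class has more than $B$ vertices. Let $G_\theta$ be the subgraph induced by the vertices whose degree in $G$ is at most $\theta$. The \emph{core} $\Sigma$ consists of the hubs that are not frequent, together with all components of $G_s$ that have at least $b$ vertices. The components of $G-\Sigma$ are the \emph{pieces}.

\begin{theorem}[Structure]\label{th:structure}
Let $n$ be sufficiently large, let $\lambda\ge(\log n)^2$, and let $G$ be $(1/\lambda)$-soft. With probability at least $1-2^{-\lambda}$ the following hold.
\begin{enumerate}
\item Every vertex of the core lies in a class of size at most $B$.
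\item Every piece contains fewer than $\lambda^2$ hubs. It has at most $B$ neighbours, all of them hubs.
\item A vertex with more than $\lambda^{20}$ neighbours that are hubs is alone in its class.
\end{enumerate}
\end{theorem}

For fixed $\varepsilon$ one may take $B=2^{O((\log\log n)^8)}$. We have not optimised any exponent.

Sections~\ref{sec:examples} and~\ref{sec:remarks} contain examples and problems, and Section~\ref{sec:plan} outlines the proof. Sections~\ref{sec:marks}--\ref{sec:large} contain the probabilistic work. Both theorems are proved in Section~\ref{sec:proof}. The appendices collect the tools that we quote. We write $N(K)$ for the set of neighbours of $K$ outside $K$, and $e_u$ for the indicator vector of $u$.

\section{Structure of the Unresolved Part}\label{sec:examples}

Removing the hubs from a piece leaves components with fewer than $b$ vertices. So Theorem~\ref{th:structure} says that large classes arise in only two ways: from small graphs attached to hubs, and from small groups of hubs that carry such graphs. The following examples are not used in the proofs.

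\subsection{Large degrees}
If all degrees exceed $s$, then by (3) all classes are singletons, and every graph fractionally isomorphic to $G$ is isomorphic to $G$. This applies with high probability to samples from any regular graphon $W\le 1-\varepsilon$ of positive density, although $W$ itself is fractionally isomorphic to a constant.

\subsection{Large classes}
Take $\sqrt n$ disjoint stars of order $\sqrt n$ and keep each edge with probability $1/2$. With high probability $n^{1/4-o(1)}$ centres have the same degree and hence lie in one class. Thus pieces, and classes of hubs, can have polynomial size.

\subsection{Refinement does not suffice}
Cai, F\"urer and Immerman \cite{CFI} constructed nonisomorphic graphs with $O(k)$ edges that the $k$-dimensional Weisfeiler--Leman algorithm does not distinguish. Let $k$ be a small multiple of $\log n$. Fill $[n]$ with disjoint copies of one of these graphs and keep each edge with probability $1/2$. With high probability some copy survives intact, and it can be replaced by its mate. Hence neither fractional isomorphism nor any fixed level of the Weisfeiler--Leman hierarchy identifies the sample.

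\section{Further remarks and problems}\label{sec:remarks}

A bound polynomial in $n$ and $1/\varepsilon$ in Theorem~\ref{th:main} would put graph isomorphism in $\mathsf P$. Indeed, deleting edges with probability $n^{-2}$ leaves a graph unchanged with probability at least $1/2$.

We do not cover graphons that come arbitrarily close to both $0$ and $1$. For a $\{0,1\}$-valued graphon all the randomness lies in the choice of the points, whereas our proof resamples edges.

\begin{question}
Can $G(n,W)$ be canonically labelled in expected polynomial time for every graphon $W$?
\end{question}

\begin{question}
For fixed $\varepsilon$, does Theorem~\ref{th:structure} hold with $b$ and $B$ polylogarithmic in $n$?
\end{question}

\section{Structure of the proof}\label{sec:plan}

A tie forces many coincidences, but each may be only mildly improbable, and a union bound over the vertices involved costs a factor $n$ per vertex. We avoid this cost by first exposing almost all of $G$. The exposed part yields short lists of candidates, and the rest still has enough randomness to break ties.
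\begin{itemize}
\item Section~\ref{sec:small}: a vertex in a large class cannot lie in a large connected set of vertices of small degree.
\item Section~\ref{sec:reach}: a frequent vertex reaches few vertices of large degree. It is important that their number is much smaller than their degrees.
\item Section~\ref{sec:chains}: these short lists bound the number of ties among nearby hubs.
\item Section~\ref{sec:proof}: we assemble a canonical labelling by permutation group methods. The bound on ties controls the size of each subproblem.
\end{itemize}
Exposing a random graph in two rounds is the standard sprinkling method. Comparing two vertices by exposing their neighbourhoods layer by layer goes back to Bollob\'as \cite{Bol}; see also \cite{AKM}.

\section{Marked pairs}\label{sec:marks}

In Sections~\ref{sec:marks}--\ref{sec:large} we work under the hypotheses of Theorem~\ref{th:structure}. In particular $L$ is large. Put
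\[
\ell=\lambda^3,\qquad h=\lambda^{20},\qquad \eta=\lambda^{-10}.
\]
An event is \emph{negligible} if its probability is at most $2^{-2\lambda}$.

Given $G$, independently \emph{mark} each edge with probability $\eta$ and each non-edge $e$ with probability $\eta p_e/(1-p_e)$. This is possible for any rate at most $1/\lambda$ in place of $\eta$, and on one occasion we use the rate $1/\lambda$. Let $Z$ be the set of marked pairs, let $G^0=G-Z$, and let $\deg_0$ denote degrees in $G^0$.

A pair $e$ is a marked edge with probability $\eta p_e$, and a marked non-edge with the same probability. Therefore:

\begin{claim}
Conditionally on $(G^0,Z)$, the marked pairs are edges of $G$ independently with probability $1/2$.
\end{claim}

We reveal these coins adaptively. To \emph{open} a vertex is to reveal all marked pairs that contain it. We repeatedly use the following observation.
\begin{itemize}
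\item[(T)] If $\PP(E'\mid G)\ge 1/2$ for every $G$ in an event $E$, then $\PP(E)\le 2\PP(E')$.
\end{itemize}

A marking is \emph{typical} if each vertex $y$ lies in at most $2\eta\deg(y)+\lambda$ marked edges, and in at least $\eta\deg(y)/2$ of them when $\deg(y)\ge s/2$. By Chernoff's bound, for every $G$ the marking is typical with probability $1-o(1)$. For a typical marking,
\begin{equation}\label{eq:typical}
\deg_0(y)\le\theta\le 3s\quad\Longrightarrow\quad \deg(y)\le\theta+10\eta s .
\end{equation}

\begin{claim}\label{cl:ties}
Consider a graph in which some pairs are independent fair coins and all others are fixed. Let $\{y_i,y_i'\}$, $i\in[r]$, be disjoint pairs of vertices, each vertex lying in at least $\kappa$ coins. For every integer $g\ge0$,
\[
\PP\big(|\deg y_i-\deg y_i'|\le g\text{ for all }i\big)\le\big((2g+1)/\sqrt\kappa\big)^{r/2}.
\]
\end{claim}
\begin{proof}
The coins between different pairs form a multigraph on $[r]$. Let $I$ be the larger side of a maximum cut. For $i\in I$, at least $2\kappa-2$ coins have exactly one end in $\{y_i,y_i'\}$. At least half of them meet no other pair indexed by $I$. Fix all coins except these. The differences $\deg y_i-\deg y_i'$, $i\in I$, are now independent. By Theorem~\ref{th:ELO}, each takes any given value with probability at most $\kappa^{-1/2}$.
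\end{proof}

\section{Vertices of small degree}\label{sec:small}

\subsection{Patches}

Let $\theta\le 3s$, and write $N_\theta(w,r)$ for the ball of radius $r$ around $w$ in $G_\theta$. The \emph{$(t,\rho)$-radius} of $w$ is the least $r\le\rho$ with $|N_\theta(w,r)|\ge t$, or $\rho$ if there is none. The ball of this radius is the \emph{$(t,\rho)$-patch} of $w$. It has at most $4st$ vertices.

\begin{claim}\label{cl:overlap}
A vertex $x$ lies in the $(t,\rho)$-patches of at most $(\rho+1)(4st)^{2+\log\rho}$ vertices.
\end{claim}
\begin{proof}
Let $X_d$ be the set of $w$ at distance $d$ from $x$ with $|N_\theta(w,d)|\le 4st$. It suffices to bound $|X_0|+\dots+|X_\rho|$. Clearly $|X_0|,|X_1|\le 4st$.

For $d\ge2$, send $w\in X_d$ to a vertex $w'$ at distance $\lceil d/2\rceil$ from $x$ on a shortest path from $x$ to $w$. Then $N_\theta(w',\lceil d/2\rceil)\subseteq N_\theta(w,d)$, so $w'\in X_{\lceil d/2\rceil}$. Every other vertex sent to $w'$ lies in $N_\theta(w,d)$. Hence $|X_d|\le 4st\,|X_{\lceil d/2\rceil}|$, and the claim follows by iteration.
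\end{proof}

Let $k_j(w)$ count the vertices at distance $j$ from $w$ in $G_\theta$ that are joined by a marked edge to a vertex at distance $j+1$. The \emph{score} of the ball $N_\theta(w,r)$ is $\sum_{j<r}\log(1+k_j(w))$.

\begin{claim}\label{cl:score}
Fix $\theta$, $\gamma$ and triples $(w_i,w_i',r_i)$, $i\in[m]$. Conditionally on $(G^0,Z)$, for any marking rate, the following event has probability at most $2^{-\gamma/2}$: each $w_i,w_i'$ are tied vertices of $G_\theta$, the $2m$ balls $N_\theta(w_i,r_i)$, $N_\theta(w_i',r_i)$ are disjoint, and the scores of the balls $N_\theta(w_i,r_i)$ sum to at least $\gamma$.
\end{claim}
\begin{proof}
Let $a_j(w,y)$ count the walks of length $j$ from $w$ to $y$ in which all vertices but the last have degree at most $\theta$. Let $f(d)=d$ for $d\le\theta$ and $f(d)=0$ otherwise. By equitability, the function
\[
\omega_j(w)=\sum_y a_j(w,y)f(\deg y)
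\]
is constant on classes.

Process the vertices in the order $w_1',w_1,w_2',w_2,\dots$. To process $w\in\{w_i',w_i\}$, open all $y$ with $a_j(w,y)>0$ for $j=0,\dots,r_i-1$ in turn. The numbers $a_j(w,y)$ are known before step $j$, and $\omega_j(w)$ is known after it.

Consider step $j$ for $w_i$. Let $Y$ be the set of vertices about to be opened for the first time. For each $y\in Y$, pick if possible one marked pair joining $y$ to a vertex that is neither open nor in $Y$. First reveal all other pairs meeting $Y$. Let $k$ count the vertices $y\in Y$ that have a picked pair and at most $\theta$ edges apart from it.

Now $\omega_j(w_i)$ is an affine function of the picked coins. It has $k$ nonzero coefficients, since $f(d+1)\ne f(d)$ exactly for $d\le\theta$. The value $\omega_j(w_i')$ is already known. By Theorem~\ref{th:ELO}, the variable
\[
(1+k)^{1/2}\,\one[\omega_j(w_i)=\omega_j(w_i')]
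\]
has conditional expectation at most $1$. The product of these variables over all $i,j$ therefore has expectation at most $1$.

On the event in the claim all the equalities hold. The vertices of $G_\theta$ opened for one centre lie in its ball. By disjointness, the vertices at distance $j$ from $w_i$ belong to $Y$, and those at distance $j+1$ are neither open nor in $Y$. Hence $k\ge k_j(w_i)$ and the product is at least $2^{\gamma/2}$. Apply Markov's inequality.
\end{proof}

\subsection{Large components}

\begin{proposition}\label{pr:small}
Outside a negligible event the following holds for $\theta\in\{s,2s\}$. If $u\in G_\theta$ lies in a class of size greater than $B/(2s)$, then its component in $G_\theta$ has fewer than $b$ vertices, all at distance less than $\ell$ from $u$.
\end{proposition}
\begin{proof}
Suppose that $G$, $\theta$, $u$ violate the statement. Put
\[
\theta_i=\theta+10\eta s\,i\le 3s\quad(0\le i\le\ell),\qquad t=2^{L^4},\qquad \rho=\lambda^{11},\qquad m=\lambda^2 .
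\]
In each $G_{\theta_i}$, call $(t,\rho)$-patches \emph{small} and $(b,\ell)$-patches \emph{large}. Two vertices \emph{conflict} if their small patches meet. By Claim~\ref{cl:overlap}, a vertex conflicts with at most $Q=2^{O(L^5)}$ vertices and lies in $2^{O(L^7)}$ large patches. As $B=2^{L^8}$, there is $v$ tied with $u$ such that, for every $i$, no vertex in the large patch of $u$ conflicts with a vertex in the large patch of $v$.

Let $R_i$ be the smaller of the $(b,\ell)$-radii of $u$ and $v$ in $G_{\theta_i}$. This sequence is nonincreasing.

\emph{Case 1: $R_0=\ell$.} The balls $N_\theta(u,\ell)$ and $N_\theta(v,\ell)$ are disjoint. Since $|N_\theta(u,\ell-1)|<b$, our assumption gives a vertex at distance $\ell$ from $u$. Mark at rate $1/\lambda$. The score of $N_\theta(u,\ell)$ is at least the number of marked edges on a shortest path to that vertex, which is at least $\lambda^2/2$ with probability $1-o(1)$. By (T) and Claim~\ref{cl:score}, this case has probability $O(n^22^{-\lambda^2/4})$.

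\emph{Case 2: $R_0<\ell$.} Choose $i$ with $R_i=R_{i+1}=:R$ and work in $G_{\theta_i}$. Let $P,P'$ be the balls of radius $R$ around $u$ and $v$, named so that $|P|\ge b$. By equitability they meet the same classes.

We find $m$ tied pairs in $P\cup P'$, each meeting $P$, with no conflict among their $2m$ vertices. Suppose that fewer pairs have been chosen. Let $X$ be the set of vertices that conflict with a chosen vertex, so $|X|\le 2mQ$. If the class of some $w\in P$ avoids $X$, pair $w$ with a vertex of its class in $P'$. Otherwise $P$ meets at most $2mQ$ classes. Since $b>2mQ(Q+1)$, one of them has more than $Q$ vertices in $P\setminus X$, and two of these do not conflict.

Name each pair $w,w'$ so that $w$ has the smaller $(t,\rho)$-radius $r$, with $w\in P$ in case of equality. The resulting $2m$ balls are disjoint. We show that $N_{\theta_i}(w,r)$ has score at least $20L^6$ with probability $1-o(1/m)$ over the marking at rate $\eta$.
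\begin{itemize}
\item Suppose that the ball has fewer than $t$ vertices. Then $r=\rho$ and $w\in P$, so some vertex has distance $\rho$ from $w$. By Chernoff's bound the score is at least $\eta\rho/2=\lambda/2$ with the required probability.
\item Otherwise some layer $j\le r$ of the ball has at least $t/(\rho+1)$ vertices. For $1\le a\le L^3/5000$, at least $t(3s)^{-a}/(\rho+1)\ge t^{1/2}$ vertices of layer $j-a$ have a neighbour in the next layer. With the required probability $k_{j-a}(w)\ge t^{1/4}$ for all these $a$, and the score is $\Omega(L^7)$.
\end{itemize}

Let $Y$ be the set of vertices within distance $R$ of $u$ or $v$ in the subgraph of $G^0$ induced by $\{\deg_0\le\theta_i\}$. It depends only on $G^0,\theta_i,u,v,R$. For a typical marking, \eqref{eq:typical} gives
\[
Y\subseteq N_{\theta_{i+1}}(u,R)\cup N_{\theta_{i+1}}(v,R).
\]
Since $R=R_{i+1}$, we get $|Y|\le 8sb$. Moreover, $Y$ contains our $2m$ vertices if one shortest path from $u$ or $v$ to each of them is unmarked. This fails with probability at most $2m\ell\eta=o(1)$.

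Now use (T), and apply Claim~\ref{cl:score} to all choices of $\theta_i,u,v,R$ with $|Y|\le 8sb$ and all choices of $m$ triples with vertices in $Y$. Case 2 has probability
\[
O(n^2\ell^2)\big((8sb)^2\rho\big)^m\,2^{-10mL^6}\le 2^{-mL^6}.\qedhere
\]
\end{proof}

If $u$ is frequent and a neighbour $w$ has degree at most $2s$, then counting the edges between their classes shows that the class of $w$ has size greater than $B/(2s)$. So Proposition~\ref{pr:small} applies to every such neighbour.

\section{Vertices of large degree}\label{sec:large}

\subsection{Reachable vertices}\label{sec:reach}

A vector is \emph{balanced} if it sums to zero on every class. If $x$ is balanced, then so are $A_Gx$ and the restriction of $x$ to any union of classes. In particular, $A_Gx$ sums to zero on the vertices of each degree.

\begin{claim}\label{cl:spread}
Let $w_1z_1,\dots,w_kz_k$ be non-edges of a graph $F$, with distinct $z_i$. Let $x$ be a vector with $x(w_i)\ne0=x(z_i)$ for all $i$. Suppose that $q$ of the $z_i$ have degrees in $F$ that differ pairwise by more than $2k$. Form $F'$ by adding each $w_iz_i$ independently with probability $1/2$. The probability that $A_{F'}x$ sums to zero on the vertices of each degree of $F'$ is at most $2^{-q}$.
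\end{claim}
\begin{proof}
If $\xi_i$ indicates the edge $w_iz_i$, then $A_{F'}x=A_Fx+\sum_i\xi_i\,x(w_i)e_{z_i}$. Call an integer $d$ \emph{stable} if the set $\{y:\deg_{F'}y\ge d\}$ does not depend on the coins. A vertex in $a$ of the pairs spoils $a$ integers, so at most $2k$ integers are unstable.

Let $d_1<\dots<d_q$ be the separated degrees. Choose stable $t_a\in[d_a-2k,d_a]$ and put $t_{q+1}=\infty$. The sets $\{y:t_a\le\deg_{F'}y<t_{a+1}\}$ are disjoint, do not depend on the coins, and each contains some $z_i$. Summing over them gives $q$ nontrivial linear equations in disjoint sets of coins.
\end{proof}

Say that $u$ \emph{reaches $z$ in $j$ steps} if some walk of length $j\ge0$ from $u$ to $z$ has all inner vertices of degree at most $2s$. Call a vertex \emph{big} if its degree exceeds $s/2$.

\begin{proposition}\label{pr:reach}
The event that the conclusion of Proposition~\ref{pr:small} holds and one of the following fails is negligible.
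\begin{enumerate}
\item Every frequent vertex reaches at most $h$ big vertices.
\item Every vertex that is tied with another has at most $h$ big neighbours.
\end{enumerate}
\end{proposition}
\begin{proof}
By Proposition~\ref{pr:small}, a frequent vertex needs at most $\ell+1$ steps to reach anything, and it passes only through components of $G_{2s}$ with fewer than $b$ vertices. Consequently,
\begin{equation}\label{eq:private}
\text{a vertex of degree at most $4s$ is reached by at most $10s^2b$ frequent vertices.}
\end{equation}
Suppose that $u$ violates (1). There is a least $j\le\ell$ such that at least $\lambda^{16}$ big vertices are first reached from $u$ in $j+1$ steps. At most $h$ big vertices are reached within $j$ steps. Put $k=\lambda^3$ and $q=\lambda^2$.

\emph{Selection.} The following procedure is defined for any $(G^0,Z)$, $u$ and $j$. If $j=0$, open nothing. Otherwise open $u$, and then, for $i=1,\dots,j-1$, open the vertices with $\deg_0\le 2s$ that $u$ reaches in $i$ steps. This determines the vertices reached within $j$ steps. A marked pair $wz$ is \emph{eligible} if
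\begin{itemize}
\item $w$ is first reached in $j$ steps, and $\deg_0(w)\le 2s$ in case $j\ge1$;
\item $z$ is not reached within $j$ steps and lies in at least $\eta s/5$ unrevealed marked pairs.
\end{itemize}
Neither end of an eligible pair is open. If possible, select by a fixed rule $k$ eligible pairs $w_iz_i$ with distinct $z_i$. Let $F$ be $G$ without the selected pairs.

For our $G,u,j$, the selection succeeds with probability $1-o(1)$ over the marking. Indeed, let $z$ be a big vertex first reached in $j+1$ steps. Its open neighbours must have degree greater than $2s$, so there are at most $h$ of them. For a typical marking, $z$ thus lies in at least $\eta s/4-h\ge\eta s/5$ unrevealed marked pairs. The last edge of a shortest walk by which $u$ reaches $z$ is then eligible if it is marked. Finally, $\eta\lambda^{16}=\lambda^6$ is much larger than $k$.

\emph{Separation.} Condition on a successful selection. Suppose that no $q$ of the $z_i$ have $F$-degrees differing pairwise by more than $2k$. Then the $z_i$ split into at most $q$ groups, with degrees differing by at most $4k$ in each group. There are at most $q^k$ splittings, and each has at least $(k-q)/2$ disjoint pairs inside its groups. Each $z_i$ lies in at least $\eta s/6$ coins that are neither revealed nor selected. By Claim~\ref{cl:ties}, separation fails with probability at most
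\[
q^k\big((8k+1)/\sqrt{\eta s/6}\big)^{k/5}\le 2^{-k}.
\]

\emph{A balanced vector.} For a vertex $v$ we define a vector $x^G$. If $j=0$, put $x^G=e_u-e_v$. If $j\ge1$ and $\deg y>3s$, put $x^G(y)=0$. Otherwise let $x^G(y)$ be the number of walks of length $j$ from $u$ to $y$ with inner degrees at most $2s$, minus the same number for $v$. If $u,v$ are tied, then $x^G$ is balanced. Define $x^F$ in the same way, using the edges and degrees of $F$.

Return to our $G,u,j$, with a typical marking and a successful selection. By \eqref{eq:private}, there is $v$ tied with $u$ that is not an end of a selected pair and reaches no end of degree at most $4s$. We claim that
\begin{equation}\label{eq:vector}
x^F=x^G,\qquad x^F(w_i)\ne0,\qquad x^F(z_i)=0\qquad(i\in[k]).
\end{equation}
This is clear for $j=0$. Let $j\ge1$, so that neither $u$ nor $v$ is an end. An end with $\deg_0>2s$ cannot be an inner vertex of a counted walk in $G$ or in $F$. Any other end has degree at most $3s$ by \eqref{eq:typical}. It is not reached from $v$, nor from $u$ within $j-1$ steps. Vertices that are not ends have the same edges in both graphs. By induction on the length, the counted walks are the same in $G$ and $F$.

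Each $w_i$ has degree at most $3s$ in both graphs and is reached in $j$ steps from $u$ but not from $v$. Each $z_i$ either has degree greater than $3s$ in both graphs, or is reached in $j$ steps from neither vertex. This proves \eqref{eq:vector}.

\emph{Conclusion.} For fixed $u,j,v$, condition on the selection and on $F$. The selected pairs are still independent fair coins. If separation holds and $x^F$ satisfies the last two conditions in \eqref{eq:vector}, then by Claim~\ref{cl:spread} the vector $A_Gx^F$ is balanced with probability at most $2^{-q}$. By (T), a violation of (1) has probability at most $2n^2(\ell+1)(2^{-k}+2^{-q})$.

For (2), fix the tied pair $u,v$ first. Repeat the argument with $j=0$, declaring the pair $uv$ ineligible. Then \eqref{eq:vector} is immediate, and frequency is not needed.
\end{proof}

Let $\mathcal G$ be the event that the conclusion of Proposition~\ref{pr:small} and both statements of Proposition~\ref{pr:reach} hold.

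\subsection{Chains of hubs}\label{sec:chains}

A hub $z$ is \emph{linked} to a vertex $y$ if they are joined by a path, possibly trivial, with no hub among its inner vertices. A \emph{chain} is a sequence of vertices in which every term after the first two is a hub linked to a frequent earlier term.

\begin{claim}\label{cl:chain}
Let $N\le\lambda^4$ and $D\ge s$. The probability that $\mathcal G$ holds and some chain of length at most $N$ contains $r$ disjoint tied pairs of degree at least $D$ is at most $2n^2\lambda^{28N}D^{-r/5}$.
\end{claim}
\begin{proof}
Let $\mathcal L(y)$ consist of the vertices with $\deg_0>s/2$ that are joined to $y$ by a path in $G^0$ whose inner vertices have $\deg_0\le s$. These lists depend only on $G^0$. Suppose that $\mathcal G$ holds and the marking is typical. By \eqref{eq:typical}, every hub has $\deg_0>s/2$, and $y$ reaches every vertex of $\mathcal L(y)$. So $|\mathcal L(y)|\le h$ for frequent $y$.

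By Proposition~\ref{pr:small} with $\theta=s$, the links of the chain are realised by paths of length at most $\ell+1$. Since $N(\ell+1)\eta=o(1)$, these paths are all unmarked with probability $1-o(1)$. In that case every term after the first two lies in a list of size at most $h$ that belongs to an earlier term.

Given $(G^0,Z)$, there are at most $n^2(Nh)^N$ such sequences. Each has at most $N^N$ choices of the pairs, which gives at most $n^2\lambda^{28N}$ choices in all. We need only consider choices in which each paired vertex lies in at least $\eta D/2\ge D^{4/5}$ marked pairs. Apply Claim~\ref{cl:ties} with $g=0$, and then (T).
\end{proof}

Let $m(G)$ be the largest number of hubs in a piece.

\begin{proposition}\label{pr:hubs}
For integers $1\le x\le\lambda^2$ we have $\PP(\mathcal G,\ m(G)\ge x)\le 2n^2\lambda^{-x}$.
\end{proposition}
\begin{proof}
Hubs in pieces are frequent. If $m(G)\ge x$, there are distinct frequent hubs $y_1,\dots,y_x$, each after the first linked to an earlier one.

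Copy this configuration at random. Choose $y_1'$ uniformly in the class of $y_1$. Imitate each linking path step by step, always moving to a uniformly random neighbour in the appropriate class. By equitability, each resulting $y_i'$ is uniform in the class of $y_i$. Since $x<B$, some outcome has $y_i'\ne y_i$ for all $i$.

The chain $y_1,y_1',\dots,y_x,y_x'$ has at least $x$ distinct vertices and meets no class in exactly one vertex. It therefore contains at least $x/3$ disjoint tied pairs of hubs. Claim~\ref{cl:chain} with $N=2x$ and $D=s$ gives the bound $2n^2\lambda^{56x-200x/3}$.
\end{proof}

\section{Proofs of Theorems~\ref{th:structure} and~\ref{th:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{th:structure}]
With probability at least $1-2^{-\lambda}$, the event $\mathcal G$ holds and $m(G)<\lambda^2$. Then (3) follows from Proposition~\ref{pr:reach}(2). By Proposition~\ref{pr:small}, a component of $G_s$ with at least $b$ vertices contains no frequent vertex and has no frequent neighbour. This proves (1) and shows that all neighbours of a piece are hubs.

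A piece without hubs has at most $bs\le B$ neighbours. If a piece has hubs, then each of its neighbours is linked to one of them, so it has at most $\lambda^2h\le B$ neighbours. This proves (2).
\end{proof}

For the algorithm we use the terminology of Appendix~\ref{app:cosets}. Let $F$ be a vertex-coloured graph with ordered colours, and let $S$ be a union of colour classes. For a component $K$ of $F-S$, let $F\langle K\rangle$ be the coloured graph on $K\cup N(K)$ formed by the edges that meet $K$. Its canonical form is the \emph{type} of $K$. Components $K,K'$ are \emph{parallel} if some isomorphism $F\langle K\rangle\to F\langle K'\rangle$ fixes $N(K)$ pointwise.

The next claim combines canonical placement in the style of Babai and Luks \cite{BL} with Theorem~\ref{th:wiebking}.

\begin{claim}\label{cl:glue}
Suppose that all colour classes in $S$ and all sets $N(K)$ have size at most $B$. Suppose that each type has at most $M$ pairwise nonparallel components, where $M\ge1$. Given canonical cosets for all $F\langle K\rangle$, one can compute a canonical coset for $F$ in time $|V(F)|^{O(1)}(BM)^{(\log B)^{O(1)}}$.
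\end{claim}
\begin{proof}
We form a canonically ordered list of objects. Each lives on a union $V\subseteq S$ of colour classes with $|V|\le B^2$.

For every two colour classes in $S$, possibly equal, take the set of edges between them. For every type with $N(K)\neq\emptyset$, let $V$ be the union of the colour classes that meet $N(K)$. This set depends only on the type. For $K$ of this type, let $\Lambda_K$ be the coset of all labellings of $V$ that list $N(K)$ first, in an order induced by a canonical labelling of $F\langle K\rangle$. Two components of this type are parallel exactly when these cosets are equal. The object for the type consists of its at most $M$ distinct cosets, grouped in order of multiplicity.

A colour-preserving permutation of $S$ extends to an automorphism of $F$ exactly when it preserves every object on the list.

Start with the coset $\Lambda$ of labellings of $S$ that list the colours in order, and treat the objects in turn. For an object $X$ on $V$, let $\Lambda|V$ be the coset induced on $V$. By Theorem~\ref{th:wiebking}, compute the canonical coset $\Lambda^*$ of the pair $(\Lambda|V,X)$. The set of permutations $(\Lambda|V)\circ\tau^{-1}$ is the same for all $\tau\in\Lambda^*$. Let $\pi$ be its lexicographically least element, and replace $\Lambda$ by
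\[
\{\sigma\in\Lambda:\ \sigma|V\in\pi\circ\Lambda^*\}.
\]
This step commutes with isomorphisms, and it replaces the underlying group by the stabiliser of $X$. At the end, the group of $\Lambda$ is the restriction of $\operatorname{Aut}(F)$ to $S$.

Take any $\sigma\in\Lambda$. For each $K$, choose a canonical labelling of $F\langle K\rangle$ for which the induced sequence of $\sigma$-labels of $N(K)$ is lexicographically least. Sort the components by type and then by this sequence. Number their vertices consecutively, following the chosen labellings. The resulting labelled graph is independent of all choices, and it is our canonical form.

The group $\operatorname{Aut}(F)$ is generated by extensions of generators of its restriction to $S$, by exchanges of parallel components, and by automorphisms of the $F\langle K\rangle$ that fix $N(K)$ pointwise. Apart from the calls to Theorem~\ref{th:wiebking}, all steps take polynomial time.
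\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume that $n$ is large. Put $L=\lfloor(\log n)^c\rfloor$, with an absolute constant $0<c\le 1/8$ chosen below. Then $\lambda$ exceeds every fixed power of $\log n$.

\emph{The algorithm.} Compute the classes, the core and the pieces. If (1) or (2) of Theorem~\ref{th:structure} fails, apply Theorem~\ref{th:wiebking} to $G$. Otherwise colour each vertex by its class and by whether it lies in $\Sigma$, and compute canonical cosets in three rounds.
\begin{enumerate}
\item[(a)] For each component $K$ of $G_s$ with fewer than $b$ vertices, apply Theorem~\ref{th:wiebking} to $G\langle K\rangle$. This graph has at most $B$ vertices.
\item[(b)] For each piece $K$, apply Claim~\ref{cl:glue} to $F=G\langle K\rangle$, with $S$ the set of hubs in $K\cup N(K)$.
\item[(c)] Apply Claim~\ref{cl:glue} to $F=G$, with $S=\Sigma$.
\end{enumerate}
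The size conditions of the claim follow from (1) and (2). The case distinction and the colours are invariant under isomorphism, so the algorithm is correct on every graph. Since $M\le n$, its worst-case time is $2^{(\log n)^{O(1)}}$.

If $\varepsilon<1/\lambda$, then $\log(1/\varepsilon)>L$, and this worst-case bound already proves the theorem. Assume from now on that $\varepsilon\ge1/\lambda$. Events of probability $2^{-\lambda}$ contribute $o(1)$ to the expected time. So we may restrict to the event that $\mathcal G$ holds and $m(G)<\lambda^2$, on which rounds (a)--(c) are used.

\emph{Bounding $M$.} Put $D=2^{\sqrt{\log n}}\ge s$. A \emph{part} is a piece that contains a hub, or a component of $G_s$ that contains a frequent vertex. Let $r(G)$ be the largest number of disjoint tied pairs of degree at least $D$ inside $N(K)\cup N(K')$, over all parts $K,K'$; put $r(G)=0$ if there are no parts. We claim that in (b) and (c) we may take
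\begin{equation}\label{eq:M}
M\le\max\{BD,\ (B^2+1)^{3r(G)}\}.
\end{equation}
Consider a type with more than $BD$ components. Their vertices are frequent, so they are parts. Fix one of them, $K_0$. For each $K$ of this type choose an isomorphism $\varphi_K:F\langle K_0\rangle\to F\langle K\rangle$.

A vertex $z\in N(K_0)$ has at most $B$ possible images. Hence one of its images is adjacent to more than $D$ components. All vertices of that colour therefore have degree greater than $D$.

If $\varphi_K$ moves $x$ vertices of $N(K_0)$, then by injectivity at least $x/3$ of the tied pairs $\{z,\varphi_K(z)\}$ are disjoint. Thus $x\le 3r(G)$. There are at most $(B^2+1)^{3r(G)}$ possible restrictions of $\varphi_K$ to $N(K_0)$, and components with equal restrictions are parallel. This proves \eqref{eq:M}.

It follows that the running time is at most
\[
n^{O(1)}\,2^{(\sqrt{\log n}+r(G))L^{C_1}}
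\]
for an absolute constant $C_1\ge1$. Choose $c=1/(8C_1)$. Using the worst-case bound when $r(G)>\lambda$, we see that the time is at most
\begin{equation}\label{eq:time}
n^{O(1)}\,2^{\min\{r(G),\lambda\}(\log n)^{1/8}}.
\end{equation}

\emph{The tail of $r(G)$.} Let $a=\lceil(\log n)^{1/4}\rceil$ and let $1\le x\le\lambda$ be an integer. Suppose that $r(G)\ge x$, witnessed by $K,K'$, and that $m(G)<ax$.

Start a chain with one frequent vertex from each of $K,K'$, taking a hub when the part has one. Continue with the other hubs of $K$ and $K'$ in a suitable order, and finish with $2x$ paired neighbours. This chain has length at most $4ax$. By Proposition~\ref{pr:hubs} and Claim~\ref{cl:chain},
\[
\PP(\mathcal G,\ r(G)\ge x)\le 2n^2\lambda^{-ax}+2n^2\lambda^{112ax}D^{-x/5}\le 4n^22^{-ax},
\]
because $aL=o(\sqrt{\log n})$. By \eqref{eq:time}, the expected running time is at most
\[
n^{O(1)}\Big(1+\sum_{x=1}^{\lambda}4n^2\,2^{x((\log n)^{1/8}-a)}\Big)=n^{O(1)}.\qedhere
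\]
\end{proof}

\appendix
\section{Sums of independent variables}

\begin{theorem}[Erd\H{o}s \cite{Erd}]\label{th:ELO}
Let $\xi_1,\dots,\xi_k$ be independent fair $\{0,1\}$-valued coins and let $a_1,\dots,a_k$ be nonzero reals. Then $\sum a_i\xi_i$ takes any given value with probability at most $\binom{k}{\lfloor k/2\rfloor}2^{-k}\le(k+1)^{-1/2}$.
\end{theorem}

We use Chernoff's bound in the following form. A binomial variable $X$ with mean $\mu$ satisfies $\PP(X\le\mu/2)\le e^{-\mu/8}$ and $\PP(X\ge2\mu+\lambda)\le e^{-\lambda/3}$.

\section{Labelling cosets}\label{app:cosets}

A \emph{labelling} of $V$ is a bijection $V\to[|V|]$. It induces a labelling of each subset by relative order. A \emph{labelling coset} is a set $\tau\circ\Gamma$, where $\tau$ is a labelling and $\Gamma\le\operatorname{Sym}(V)$ is given by generators. Restrictions to invariant sets, preimages under restriction, pointwise stabilisers and lexicographically least elements of cosets are computable in polynomial time \cite{Ser}.

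Following Schweitzer and Wiebking \cite{SW}, an \emph{object} on $V$ is built from elements of $V$ and labelling cosets of $V$ by forming finite sets and tuples. A \emph{canonical form} assigns to each object an isomorphic object on $[|V|]$, the same one for isomorphic inputs. The \emph{canonical coset} is the set of all isomorphisms from the object to its canonical form. It is a coset of the automorphism group.

The following theorem extends Babai's canonisation algorithm \cite{Bab19}.

\begin{theorem}[Wiebking \cite{Wie}]\label{th:wiebking}
A canonical coset of an object of size $N$ on a ground set $V$ can be computed deterministically in time $(N+|V|)^{(\log|V|)^{O(1)}}$.
\end{theorem}

\begin{thebibliography}{99}
\bibitem{AKM} M. Anastos, M. Kwan and B. Moore, \emph{Smoothed analysis for graph isomorphism}, STOC 2025.
\bibitem{Bab16} L. Babai, \emph{Graph isomorphism in quasipolynomial time}, STOC 2016.
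\bibitem{Bab19} L. Babai, \emph{Canonical form for graphs in quasipolynomial time}, STOC 2019.
\bibitem{BES} L. Babai, P. Erd\H{o}s and S. M. Selkow, \emph{Random graph isomorphism}, SIAM J. Comput. 9 (1980), 628--635.
\bibitem{BK} L. Babai and L. Ku\v{c}era, \emph{Canonical labelling of graphs in linear average time}, FOCS 1979.
\bibitem{BL} L. Babai and E. M. Luks, \emph{Canonical labeling of graphs}, STOC 1983.
\bibitem{Bol} B. Bollob\'as, \emph{Distinguishing vertices of random graphs}, Ann. Discrete Math. 13 (1982).
\bibitem{CFI} J.-Y. Cai, M. F\"urer and N. Immerman, \emph{An optimal lower bound on the number of variables for graph identification}, Combinatorica 12 (1992), 389--410.
\bibitem{CL} M. Chen and G. Li, \emph{Graph isomorphism in $2^{o(\log^2n)}$ time via common extensions of local bijections}, arXiv:2612.35979.
\bibitem{CP} T. Czajka and G. Pandurangan, \emph{Improved random graph isomorphism}, J. Discrete Algorithms 6 (2008), 85--92.
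\bibitem{Det} \emph{Deterministic graph isomorphism in $n^{o(\log n)}$ time}, arXiv:2612.39483.
\bibitem{Erd} P. Erd\H{o}s, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. 51 (1945), 898--902.
\bibitem{GRS} J. Gaudio, M. Z. R\'acz and A. Sridhar, \emph{Average-case and smoothed analysis of graph isomorphism}, Ann. Appl. Probab. 35 (2025).
\bibitem{GR} J. Greb\'ik and I. Rocha, \emph{Fractional isomorphism of graphons}, Combinatorica 42 (2022), 365--404.
\bibitem{HJ} M. Hajiaghayi and M. JafariRaviz, \emph{Deterministic $n^{O(\log n)}$ graph isomorphism algorithm via inherited decompositions}, arXiv:2611.01399.
\bibitem{LM} N. Linial and J. Mosheiff, \emph{On the rigidity of sparse random graphs}, J. Graph Theory 85 (2017), 466--480.
\bibitem{RSU} M. V. Ramana, E. R. Scheinerman and D. Ullman, \emph{Fractional isomorphism of graphs}, Discrete Math. 132 (1994), 247--265.
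\bibitem{SW} P. Schweitzer and D. Wiebking, \emph{A unifying method for the design of algorithms canonizing combinatorial objects}, STOC 2019.
\bibitem{Ser} \'A. Seress, \emph{Permutation Group Algorithms}, Cambridge University Press, 2003.
\bibitem{Tin} G. Tinhofer, \emph{Graph isomorphism and theorems of Birkhoff type}, Computing 36 (1986), 285--300.
\bibitem{VZ} O. Verbitsky and M. Zhukovskii, \emph{Canonical labelling of sparse random graphs}, STACS 2025.
\bibitem{Wie} D. Wiebking, \emph{Graph isomorphism in quasipolynomial time parameterized by treewidth}, ICALP 2020; full version arXiv:1911.11257.
\end{thebibliography}
\end{document}
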